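\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{qu}[thm]{Question}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\SS{\mathbb S}
\def\K{\mathfrak K}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\T{\mathcal T}
\def\W{\mathcal W}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Short ears, pentagons, and the top degree of the Feynman transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
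We study trivalent graphs modulo the IHX relation, which form the top degree of the Feynman transform of the commutative operad. We prove that every such graph is a linear combination of graphs that can be built from a point by attaching paths with at most five edges. This holds over the integers, with or without the odd twist, and with coefficients in any local system on Outer space. In particular no weight system is supported on graphs of girth at least six, and in loop order $g$ the graphs with $g/5$ disjoint cycles span.

The same method shows that rationally the top degree has dimension at most $g^{o(g)}$ for any fixed number of legs, although there are $g^{g+o(g)}$ trivalent graphs. This bounds the top weight part of the middle cohomology of the moduli spaces $M_{g,n}$.
\end{abstract}

\maketitle

\section*{Introduction}

Solutions of the quantum master equation are algebras over a Feynman transform \cite{GK,Ba}. Kaufmann, Ward and Z\'u\~niga \cite{KWZ} established this correspondence uniformly for many types of graphs and traced all of its signs to the odd twist $\K$. The universal invariants of solutions are therefore given by the homology of the transform. For the commutative operad this is Kontsevich's graph homology \cite{Ko}, and it is largely unknown.

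This paper is about the top degree, which is the part seen by cubic actions. It is spanned by trivalent graphs subject to the IHX relation. With the classical signs it is the space of Jacobi diagrams \cite{BN}. With the twist $\K$ it controls the top weight part of the middle cohomology of $M_{g,n}$ \cite{CGP}. With local coefficients it is the top compactly supported cohomology of Outer space \cite{CuV,CV,Ku}.

A typical trivalent graph with $g$ loops is locally a tree. It has very few short cycles and no small subgraph with two loops. Our main result is that such graphs are never needed. Call a connected graph $\Gamma$ \emph{short-eared} if there is a chain
\[
\{\text{a vertex}\}=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_g=\Gamma
\]
in which each step attaches a path with at most five edges along its two endpoints. The endpoints may coincide. These paths are the \emph{ears}.

\begin{thmA}
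Let $g\geq2$. Modulo IHX, every marked trivalent graph of loop order $g$ is an integral linear combination of short-eared marked graphs.
\end{thmA}

Since the graphs are marked, the statement passes to every coefficient system and to both twists. The first ear is a cycle, so graphs of girth at most five span. We also deduce that graphs with at least $g/5$ disjoint cycles span. Without the relation one can only guarantee a number of disjoint cycles of order $g/\log g$ \cite{EP}.

Let $E(g,n)$ be the rational vector space of connected trivalent graphs with $g$ loops and $n$ labeled legs modulo IHX, for either twist.

\begin{thmB}
There is a constant $C$ such that for all $g\geq3$ and $n\geq0$
\[
\dim E(g,n)\leq n!\binom{n+5g}{n}\,C^g(\log g)^{7g}.
\]
The same bound holds for $\mathrm{Gr}^W_{6g-6+2n}H^{3g-3+n}(M_{g,n};\Q)$.
\end{thmB}

For the proofs we draw a graph from bottom to top, so that it is composed of \emph{splits} of one strand into two, \emph{merges} of two strands into one, and \emph{rungs} between two strands. Three principles govern these operations.
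\begin{enumerate}
\item As long as there are no merges, the last operation can be moved to any prescribed strand.
\item A later split cancels an earlier merge, wherever the two take place.
\item Just above the first merge, the strands are antisymmetric up to simpler terms.
\end{enumerate}
The first two give Theorem A, and the third gives Theorem B.

These results fall short of a computation of the top degree, and they say nothing about the lower degrees. In particular they do not decide whether Jacobi diagrams with an odd number of unlabeled legs vanish.

In \S\ref{beadsec} we set up graphs with beads, which treat markings and legs together. In \S\ref{opsec} we introduce the three operations and prove principles (1) and (2). Theorem A and its consequences are in \S\ref{earsec}. Principle (3) and Theorem B are in \S\ref{sizesec}. In \S\ref{sumsec} we compare with earlier work and state two questions.

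\section{Graphs with beads and the odd twist}\label{beadsec}

\subsection{Diagrams}
Fix a commutative ground ring and a cocommutative Hopf algebra $H$ over it, with counit $\epsilon$, antipode $S$ and coproduct $\Delta h=h'\otimes h''$.

\begin{df}
Let $X$ be a finite set. An \emph{$X$-diagram} is a connected graph whose vertices are trivalent and cyclically ordered and whose legs are labeled by $X$. Every edge and every leg is directed and carries an element of $H$, called its \emph{bead}. For $|X|=2$ we allow the \emph{strut}, which has no vertices.

The module $\D(X)$ is spanned by the $X$-diagrams, subject to the following relations.
\begin{enumerate}
\item A diagram is linear in each bead. Reversing an edge or a leg applies $S$ to its bead.
\item If the three flags at a vertex point away from it, then multiplying their beads at this end by $h',h'',h'''$ multiplies the diagram by $\epsilon(h)$.
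\item Reversing the cyclic order at a vertex changes the sign (AS).
\item The IHX relation holds at every edge that has bead $1$ and two distinct endpoints.
\end{enumerate}
For $g\geq2$ let $\D_g$ be the part of $\D(\emptyset)$ of loop order $g$.
\end{df}

By relation (2), a bead can be pushed off any edge that has two distinct endpoints. Properties such as being short-eared always refer to the underlying graph and ignore the beads.

\begin{ex}[Markings]\label{markex}
Let $H=\Z[F_g]$ be the group ring of a free group. A closed diagram with beads in $F_g$ determines a homomorphism $\pi_1\Gamma\to F_g$ up to conjugation, and the relations respect it. Let $\T_g\subset\D_g$ be the direct summand on which this homomorphism is an isomorphism. This is the $\Out(F_g)$-module of marked trivalent graphs modulo IHX. Up to the determinant character, it is the top compactly supported cohomology of Outer space. The top degree of the graph complex with coefficients in a module $V$ is $V\otimes_{\Out(F_g)}\T_g$; see \cite{CV,Ku}.
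\end{ex}

\begin{ex}[Hairs]\label{hairex}
Let $H$ be the tensor algebra on a set of primitive generators. Draw a generator as a \emph{hair}, that is, as an additional leg attached to the edge. Relation (2) then becomes an IHX relation. Conversely, in a graph with legs and at least two loops, IHX turns every tree hanging off the core into hairs. Hence, if the generators are $1,\dots,n$, the multilinear part of $\D_g$ surjects onto the space of graphs with $n$ labeled legs.

To have both markings and hairs, take the free product of the two Hopf algebras.
\end{ex}

\subsection{The twist}\label{twistsec}
The twist $\K$ orients a graph by an ordering of its edges. For trivalent graphs this is equivalent, up to the sign representation on the legs, to cyclic orders at the vertices together with an orientation of $H_1(\Gamma;\Q)$; see \cite{GK,CV}. We use the second description. The top degree of the Feynman transform of the cyclic operad $Com$ is then the twisted version of $E(g,n)$.

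Each of the defining relations identifies the first homology groups of the graphs that occur in it. An identity derived from these relations therefore remains true in the twisted case, provided its terms are oriented compatibly. We will not mention the twist again until \S\ref{sizesec}.

\section{Splits, rungs and merges}\label{opsec}

\subsection{The operations}
We use four operations on the legs of a diagram.
\begin{itemize}
\item The \emph{bead} $h_j$ places $h\in H$ at the outer end of the leg $j$.
\item The \emph{rung} $t_{jk}$ joins the legs $j$ and $k$ by a new edge. It adds two vertices.
\item The \emph{split} $\delta_{jk}$ attaches a vertex to one leg and produces two legs $j,k$.
\item The \emph{merge} $\mu_{ab}$ attaches a vertex to the legs $a,b$ and produces one leg.
\end{itemize}
We fix the cyclic orders by writing trees in the notation of metric Lie algebras. If $\Omega=e_\alpha\otimes e^\alpha$ denotes the strut, then
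\[
t(y\otimes z)=[e_\alpha,y]\otimes[e^\alpha,z],\qquad
\delta(y)=[y,e_\alpha]\otimes e^\alpha,\qquad
\mu(y\otimes z)=[y,z].
\]
We write $P$ for the exchange of two legs.

Operations on disjoint legs commute. The defining relations give the following identities, in which $i$ is the leg produced by $\mu_{ab}$ and $r$ is the leg split by $\delta_{jk}$:
\begin{gather}
h\,\mu=\mu\,\Delta h,\qquad \delta\,h=\Delta h\,\delta,\qquad \Delta h\;t=t\,\Delta h,\label{beadeq}\\
t_{iq}\mu_{ab}=\mu_{ab}(t_{aq}+t_{bq}),\qquad
\delta_{jk}t_{rq}=(t_{jq}+t_{kq})\delta_{jk},\qquad
[t_{jk},t_{jq}+t_{kq}]=0,\label{rungeq}\\
\delta\mu=\pm\,t\,(1-P)\ \text{ if $\delta$ splits the leg produced by $\mu$},\qquad
\mu_{ab}\delta_{ja}=\pm\,t_{ij}.\label{ihxeq}
\end{gather}

We need one more identity. Let $Y=\mu_{ab}t_{ja}$. This is a tree with three inputs and the two outputs $i,j$.

\begin{lem}\label{Ylem}
The tree $(1+P_{ij})Y$ is a sum of three terms $\pm t_{ij}\mu$, in each of which $\mu$ merges two of the three inputs.
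\end{lem}

\begin{proof}
Call the inputs $a,b,c$, where $c$ enters on the strand $j$. Let words in the inputs act on the first factor of $\Omega$ by brackets. Then
\[
Y=[[e_\alpha,a],b]\otimes[e^\alpha,c]=bac\cdot\Omega,\qquad
PY=-cab\cdot\Omega,\qquad t(y\otimes z)=-yz\cdot\Omega .
\]
The claim follows from $bac-cab=[b,a]c+a[b,c]+[a,c]b$.
\end{proof}

\subsection{Monotone diagrams}

\begin{df}
For $|X|\geq2$ let $\M(X)\subset\D(X)$ be spanned by the diagrams obtained from the strut by beads, rungs, splits and relabelings. We call its elements \emph{monotone}, and we write $\M(n)$ when only $n=|X|$ matters.
\end{df}

The next lemma is principle (1). Like all our identities, it preserves the number of vertices.

\begin{lem}[Combing]\label{comblem}
Fix $j\in X$. Then $\M(X)$ is spanned by the elements
\[
h_j\,t_{jk}\,u'\qquad\text{and}\qquad h_j\,\delta_{jk}\,u''
\]
with $h\in H$, $k\in X\setminus\{j\}$ and $u',u''$ monotone, together with the beaded struts if $|X|=2$.
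\end{lem}

\begin{proof}
Let $\N\subset\M(X)$ be the span of these elements. We first show that $\N$ is stable under beads and rungs. This is clear for the beads on $j$, for the rungs at $j$, and for beads applied to a strut.

Any other bead or rung commutes with $h_j$. It also commutes with $t_{jk}$ and $\delta_{jk}$, unless it involves $k$. For a bead $f$ on $k$, write $1\otimes f=(S(f')\otimes1)\,\Delta f''$ and move $\Delta f''$ past $t_{jk}$ or $\delta_{jk}$ by \eqref{beadeq}. For a rung $t_{kq}$ with $q\neq j$, equation \eqref{rungeq} gives
\[
t_{kq}t_{jk}=t_{jk}(t_{kq}+t_{jq})-t_{jq}t_{jk},\qquad
t_{kq}\delta_{jk}=\delta_{jk}t_{rq}-t_{jq}\delta_{jk}.
\]
In each case the result lies in $\N$. This proves the lemma for $|X|=2$.

For $|X|\geq3$ it remains to show that $\delta_{pq}u\in\N$ for monotone $u$. We may assume $j\notin\{p,q\}$. Let $r$ be the leg that is split. By induction on $|X|$ we may assume that $u$ has one of the three listed forms.

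If $u=h_jt_{jk}u'$, then $\delta_{pq}$ either commutes with $t_{jk}$ or turns it into $t_{jp}+t_{jq}$. If $u=h_j\delta_{jk}u''$, then the two splits commute unless $k=r$. In that case IHX writes $\delta_{pq}\delta_{jr}$ as $\pm\delta_{jp}\delta\pm\delta_{jq}\delta$. If $u$ is a beaded strut, we regard the bead as lying on $j$. Then $\delta_{pq}u$ is a tripod with a bead on $j$, which is $\pm h_j\delta_{jp}\Omega$.
\end{proof}

Applying a merge to this spanning set and using \eqref{ihxeq}, we obtain the following.

\begin{cor}\label{mergecor}
Let $u$ be monotone and let $a,b,j$ be three of its legs. Then $\mu_{ab}u$ is a linear combination of terms of the four types
\[
\mathrm{(i)}\ h_j\,Y\,u',\qquad
\mathrm{(ii)}\ h_j\,t_{jk}\,\mu_{ab}\,u',\qquad
\mathrm{(iii)}\ h_j\,\delta_{jk}\,\mu_{ab}\,u'',\qquad
\mathrm{(iv)}\ \text{monotone}.
\]
Here $Y$ is $\mu_{ab}t_{ja}$ or $\mu_{ba}t_{jb}$, the leg $k$ differs from $a,b,j$, and $u',u''$ are monotone with fewer vertices than $u$. \qed
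\end{cor}

\subsection{A split cancels a merge}
We now prove principle (2).

\begin{lem}\label{cancellem}
For $n\geq3$ and any choice of legs, $\delta\mu\,\M(n)\subset\M(n)$.
\end{lem}

\begin{proof}
Consider $\delta\mu u$ and use induction on the number of vertices of $u$, for all $n$ at once. If $\delta$ splits the leg $i$ produced by $\mu$, apply \eqref{ihxeq}. Otherwise it splits a leg $j\neq i$. Expand $\mu u$ by Corollary \ref{mergecor} at $j$, and move $\delta$ past $h_j$ by \eqref{beadeq}.

Terms of type (iv) stay monotone after the split. Terms of type (iii) are monotone by induction, even before the split. For type (ii), move $\delta$ past the rung by \eqref{rungeq} and apply induction to $\delta\mu u'$.

For type (i), Lemma \ref{Ylem} replaces $Yu'$ by $-P_{ij}Yu'$ and three terms $\pm t_{ij}\mu u'$. The latter are treated like type (ii). In $P_{ij}Yu'$ the leg $j$ is the one produced by the merge, so \eqref{ihxeq} applies.
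\end{proof}

\subsection{Sweeps}
A \emph{sweep} is a closed diagram obtained from the strut by a sequence of the four operations, followed by joining the last two legs. We require at least two legs at every stage. The \emph{width} of the sweep is the largest number of legs that occurs. Let $\W_N\subset\D_g$ be the span of the sweeps of width at most $N$.

For $K,D\in\D(X)$ let $\la K,D\ra$ be the closed diagram obtained by gluing equally labeled legs. An operation can be moved from one side of this pairing to the other. Beads stay beads, rungs stay rungs, and splits and merges are interchanged. In particular $\la\M(n),\M(n)\ra$ is spanned by sweeps of width $n$.

\begin{prop}\label{sweepprop}
The module $\D_g$ is the union of the $\W_N$. For $N\geq3$, the quotient $\W_N/\W_{N-1}$ is spanned by the elements $\la K,\mu u\ra$ with $K\in\M(N-1)$ and $u\in\M(N)$.
\end{prop}

\begin{proof}
Suppose that a closed diagram has bridges. Choose a bridge $e$ such that one of its sides contains no other bridge. At the end of $e$ on that side, the other two flags lie on a common cycle. Push the bead off $e$ and apply IHX. In both resulting graphs the new edge lies on a cycle, and any other edge is a bridge exactly if it was one before. So bridgeless diagrams span $\D_g$.

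A bridgeless trivalent graph has no cut vertex. By \cite{LEC}, its vertices can therefore be ordered so that every vertex except the first and the last has both an earlier and a later neighbor. This order exhibits the diagram as a sweep, which proves the first claim.

For the second claim, write $\mu^c\M(n)$ for the span of monotone diagrams with $n$ legs followed by $c\leq n-2$ merges. By \eqref{beadeq} and \eqref{rungeq} this span is stable under beads and rungs. Moreover
\[
\delta\mu^c\M(n)\subset\mu^{c-1}\M(n)\qquad(c\geq1).
\]
For $c=1$ this is Lemma \ref{cancellem}. For $c>1$ the split either commutes with the last merge, and we use induction, or it combines with that merge to give rungs by \eqref{ihxeq}.

Following a sweep of width at most $N$ step by step, we thus remain in the sum of the $\mu^c\M(n)$ with $n\leq N$. Hence $\W_N$ is spanned by the $\la\M(n),\M(n)\ra$ with $n\leq N$. For $n=N$, move operations from the first argument to the second, up to and including the last split. This gives the stated form.
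\end{proof}

\section{Short ears and their consequences}\label{earsec}

\subsection{Growing a subgraph from a merge}
By Example \ref{markex}, the following statement contains Theorem A.

\begin{thm}\label{earthm}
For every cocommutative Hopf algebra $H$ and every $g\geq2$, the module $\D_g$ is spanned by short-eared diagrams.
\end{thm}

\begin{proof}
We start with an observation.

\smallskip
$(*)$ \emph{If all legs of a diagram built from the strut by beads, rungs and splits are attached to a short-eared graph, then the result is short-eared.}
\smallskip

Indeed, read the operations in reverse order. Each rung is an ear with three edges, each split is an ear with two edges, and the strut is an ear with one edge.

We show by induction on $N$ that $\W_N$ is spanned by short-eared diagrams. A sweep of width $2$ contains a rung, and we apply $(*)$ on both sides of this rung.

Let $N\geq3$. A \emph{configuration} is an element $\la K,Cu\ra$ of the following kind.
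\begin{itemize}
\item The diagrams $u\in\M(I\sqcup R)$ and $K\in\M(O\sqcup R)$ are monotone, and the sets $I$ and $O$ are nonempty.
\item The operator $C$ has inputs $I$ and outputs $O$, and it does not touch the strands in $R$.
\item The vertices and inner edges of $C$ form a connected short-eared graph, to which all of $I$ and $O$ are attached.
\item We have $C=C^+\mu\,C^-$, where $C^-$ consists of beads, rungs and splits, and $C^+$ consists of beads, rungs and merges. The diagram $C^-u$ has $N$ legs.
\end{itemize}
The elements $\la K,\mu u\ra$ of Proposition \ref{sweepprop} are configurations with $C=\mu$. So it suffices to show that every configuration is a combination of short-eared diagrams. We use induction, first on the total number of vertices of $K$ and $u$, and then on the number of vertices of $u$.

If $R$ is empty, we apply $(*)$ twice. If $R$ is nonempty and one of $K,u$ is a beaded strut, then all legs of the other one are attached to $C$, and $(*)$ applies again.

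Otherwise choose $i\in O$ and comb $K$ at $i$ by Lemma \ref{comblem}. We may then assume that the operation of $K$ next to $C$ is, up to a bead, a rung or a split on $i$ and some other strand $j$. Seen from $C$ it is a rung or a merge. Call it $A$.

If $j\in O$, move $A$ into $C^+$. This adds an ear with at most three edges to $C$ and lowers the number of vertices of $K$.

If $j\in R$, comb $u$ at $j$. We may then assume that the last operation $B$ of $u$ is, up to a bead, a rung $t_{jk}$ or a split $\delta_{jk}$. There are three cases.

(a) $k\in I$. Move $A$ into $C^+$ and $B$ into $C^-$. There is a path which leaves $C$ along $i$, runs through $A$, follows the strand $j$, runs through $B$, and returns to $C$ along $k$. It contains all vertices of $A$ and $B$. There are at most four of these, so the path is an ear with at most five edges. We obtain a configuration with fewer vertices in $K$ and $u$.

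(b) $k\in R$ and $B$ is a rung. Then $B$ commutes with $C$, and we move it into $K$. The total number of vertices of $K$ and $u$ is unchanged, and $u$ has become smaller.

(c) $k\in R$ and $B$ is a split. Again $B$ commutes with $C$, so we may perform it after $C$. Now there are at most $N-1$ strands before the distinguished merge, and at most $N-2$ from there until $B$. After $B$ there are at most $N-1$ strands, and the operations of $K$ do not increase this number. So the element lies in $\W_{N-1}$.

In every case one of the induction hypotheses applies.
\end{proof}

\begin{cor}\label{girthcor}
For any coefficients and either twist, a weight system that vanishes on all graphs of girth at most five is zero in every loop order $g\geq2$. \qed
\end{cor}

\begin{rmk}
Five cannot be replaced by three. For trivial rational coefficients and $g\geq3$, a graph of girth at most three is a multiple of Vogel's element $t$. The character of Vogel's algebra given by $D(2,1;\alpha)$ vanishes on $t$ and is nonzero in infinitely many degrees \cite{Vo}.
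\end{rmk}

\subsection{Disjoint cycles}
Since Theorem \ref{earthm} allows hairs, it can be applied to a part of a graph while the rest is kept fixed.

\begin{thm}\label{packthm}
Let $\ell\geq1$. The module $\T_g$ is spanned by marked graphs that contain vertex-disjoint connected subgraphs, each with at most $\ell$ loops, having at least $g\ell/(3\ell+2)$ loops in total. In particular $\T_g$ is spanned by marked graphs with at least $g/5$ vertex-disjoint cycles.
\end{thm}

\begin{proof}
Suppose that subgraphs with $s$ loops in total have been chosen, and let $\Gamma'$ be what remains after deleting their vertices. We maintain the inequality
\[
b_1(\Gamma')\geq g-(3+2/\ell)\,s,
\]
starting from $s=0$. If $\Gamma'$ is a forest, we are done. Otherwise choose a component of $\Gamma'$ with $b\geq1$ loops. If $b\leq\ell$, add this component to the family.

If $b>\ell$, regard the severed edges of the component as hairs, as in Example \ref{hairex}, and apply Theorem \ref{earthm} to it. This does not affect the subgraphs already chosen or the number $b_1(\Gamma')$. In each resulting term the core of the component is short-eared. Add its subgraph $\Gamma_\ell$ to the family, together with the hair vertices lying on it.

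In the core, $\Gamma_\ell$ has $v\leq4\ell+1$ vertices and $v+\ell-1$ edges. So at most $2\ell+3$ further flags are attached to it. Deleting the edges that contain these flags destroys at most $2\ell+2$ loops, because either one of the deletions disconnects the core or the flags are paired among themselves. Hence $b_1(\Gamma')$ drops by at least $\ell$ and at most $3\ell+2$, while $s$ grows by $\ell$. The inequality persists and the process terminates.
\end{proof}

\begin{cor}\label{gencor}
As a module over $\Z[\Out(F_g)]$, the module $\T_g$ is generated by at most $g^{2g/3+o(g)}$ elements.
\end{cor}

\begin{proof}
The group permutes the markings of a graph transitively, so we count the unmarked graphs in Theorem \ref{packthm}. Choose a spanning tree that contains a spanning tree of each subgraph, and cut the other $g$ edges. This gives a trivalent tree with $2g$ leaves, on which we record the edges and leaves that belong to the subgraphs. There are $2^{O(g)}$ such decorated trees. If the subgraphs have $s$ loops in total, the leaves can be paired up again in at most $(2\ell)^s(2g)^{g-s}$ ways. Now take $\ell=\lceil\log g\rceil$.
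\end{proof}

\section{The size of the top degree}\label{sizesec}

We now work over $\Q$, with either twist. We treat the labeled legs as hairs, as in Example \ref{hairex}, and keep the names $\M(m)$ and $\W_N$ for the images in the spaces $E$. The \emph{size} of a diagram is its number of vertices, including those at which hairs are attached.

\subsection{Antisymmetry above a merge}
Let $m\geq2$. By Proposition \ref{sweepprop}, the quotient $\W_{m+1}/\W_m$ is spanned by the $\la K,D\ra$ with $K\in\M(m)$ and $D\in\mu\M(m+1)$. We filter it by the size of $K$. The next lemma is principle (3).

\begin{lem}\label{altlem}
For $\pi\in\SS_m$ we have $\la K,\pi D\ra\equiv\sgn(\pi)\la K,D\ra$, modulo $\W_m$ and modulo terms of the same form in which the size of $K$ is larger.
\end{lem}

\begin{proof}
Let $D=\mu u$ and let $i$ be the leg produced by the merge. Every permutation can be carried out by successive transpositions, each of which moves the leg that is currently produced by the merge. So it suffices to show $\la K,(1+P_{ij})D\ra\equiv0$ for $j\neq i$.

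Expand $D$ by Corollary \ref{mergecor} at $j$. Terms of types (iii) and (iv) are monotone by Lemma \ref{cancellem}, so they contribute to $\W_m$. In a term of type (ii) we move the bead and the rung into $K$. In a term of type (i) we move the bead into $K$ if it contains a hair. The same moves apply after $P_{ij}$. What remains are terms $(1+P_{ij})Yu'$. By Lemma \ref{Ylem} these end with a rung, which we also move into $K$.
\end{proof}

Without the twist we have $\la\pi K,\pi D\ra=\la K,D\ra$. With the twist there is a factor $\sgn(\pi)$, because an orientation of $H_1$ of the glued graph consists of orientations of $H_1(K)$, of $H_1(D)$ and of the reduced $H_0$ of the $m$ gluing points. So on the associated graded, the pairing factors through the sign coinvariants of $D$ and through the sign or trivial coinvariants of $K$. The $m!$ ways of gluing the two pieces therefore count only once.

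\subsection{The recursion}

\begin{nota}
A \emph{coloring} $c$ divides the legs into classes of sizes $c_1,\dots,c_p$ and declares each class symmetric or antisymmetric. Let $e(g;c)$ be the dimension of the corresponding coinvariants of $E(g,n)$, where $n=\sum c_i$. Let
\[
w_a(c)=\frac{n!}{c_1!\cdots c_p!}\binom{n+a-1}{n}
\]
be the number of $a$-tuples of words in which the $i$-th letter occurs $c_i$ times in total. Let $f(g)$ be the least number $\geq1$ such that $e(g;c)\leq f(g)\,w_{5g+1}(c)$ for all colorings $c$.
\end{nota}

Trees are spanned by combs and one-loop graphs by wheels, so $f(0)=f(1)=1$. For $g\geq2$ the number $f(g)$ is finite, since $E(g,n)$ is spanned by trivalent cores with a word on each of their $3g-3$ edges. We will use
\begin{equation}\label{wordeq}
\sum_{c'+c''=c}w_a(c')\,w_b(c'')=w_{a+b}(c),\qquad
w_a(c,m)=\binom{a+m-1}{m}w_{a+m}(c),
\end{equation}
where $(c,m)$ has one additional class of size $m$. For $m$ additional classes of size one, the second formula acquires a factor $m!$.

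\begin{lem}\label{reclem}
Let $2\leq N\leq g$. Then $f(g)\leq2g^2\max(\alpha,\beta)$, where
\[
\alpha=\max_{g_1,g_2\leq g/2}f(g_1)f(g_2)\,(7g)^{2N},\qquad
\beta=\max_{\substack{m\geq N\\ g_1+g_2=g-m+1}}f(g_1)f(g_2)\Big(\frac{7g}{m}\Big)^{2m}.
\]
\end{lem}

\begin{proof}
Our filtrations are stable under permutations of the hairs, and taking coinvariants is exact. So we may bound $\W_N$ and the quotients $\W_{m+1}/\W_m$ with $m\geq N$ separately.

Gluing connected pieces with $g_1$ and $g_2$ loops along $m$ legs gives $g=g_1+g_2+m-1$ loops. By Lemma \ref{altlem}, the quotient $\W_{m+1}/\W_m$ contributes to $e(g;c)$ at most the sum over $g_1$ of
\[
\sum_{c'+c''=c}e(g_1;c',m)\,e(g_2;c'',m)
\leq f(g_1)f(g_2)\binom{5g_1+m}{m}\binom{5g_2+m}{m}\,w_{5g-3m+7}(c).
\]
Here we used \eqref{wordeq}. Since $m\geq2$, the last factor is at most $w_{5g+1}(c)$. The product of the two binomial coefficients is at most $\binom{5g}{2m}\leq(7g/m)^{2m}$. There are at most $g^2$ pairs $(m,g_1)$, so these quotients contribute at most $g^2\beta\,w_{5g+1}(c)$.

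Next consider a sweep of width at most $N$. Each operation adds at most one loop, so we can cut the sweep at a stage where the lower part has $g_2=\lfloor g/2\rfloor$ loops. Both parts are connected. They are joined by $m$ strands with $2\leq m\leq N$, and $g_1\leq g/2$. We treat these strands as distinct legs. The estimate above is then multiplied by $(m!)^2$, which turns $(7g/m)^{2m}$ into at most $(7g)^{2N}$. So $\W_N$ contributes at most $g\,\alpha\,w_{5g+1}(c)$.
\end{proof}

\subsection{Proof of Theorem B}
For a constant $A\geq5$ put
\[
s(x)=7\log\log x+A-\frac5{\log x}\quad(x\geq3),\qquad s(x)=s(3)\quad(0\leq x\leq3).
\]
This function is positive and nondecreasing. We claim that $\log f(g)\leq g\,s(g)$ for a suitable $A$.

Put $N=\lfloor g/(\log g)^3\rfloor$. There is a $g_0\geq 6$, independent of $A$, such that for all $g>g_0$ we have $2\leq N\leq g$ and
\begin{align*}
\log(2g^2)+2N\log(7g)&\leq 3g/(\log g)^2,\\
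\log(2g^2)+2m\log(7g/m)&\leq7(m-1)\log\log g\qquad\text{for all }m\geq N.
\end{align*}
The second line holds because $7g/m\leq14(\log g)^3$. Choose $A$ so that the claim is true for $g\leq g_0$. For $g>g_0$ we obtain by induction
\begin{align*}
\log(2g^2\alpha)&\leq g\,s(g/2)+3g/(\log g)^2\leq g\,s(g),\\
\log(2g^2\beta)&\leq\max_m\big((g-m+1)\,s(g)+7(m-1)\log\log g\big)\leq g\,s(g).
\end{align*}
In the first line we used $s(g)-s(g/2)\geq5\log2/(\log g)^2$. Lemma \ref{reclem} now proves the claim. Taking $n$ classes of size one gives the bound for $E(g,n)$, with $C=e^A$.

By \cite{CGP}, the space $\mathrm{Gr}^W_{6g-6+2n}H^{3g-3+n}(M_{g,n};\Q)$ is dual to the top cohomology $\widetilde H^{3g-4+n}(\Delta_{g,n};\Q)$ of the moduli space of tropical curves. The top cells of $\Delta_{g,n}$ are the trivalent graphs, oriented by an ordering of their edges. The coboundaries of the graphs with one four-valent vertex are the IHX relations. So this cohomology is a quotient of the twisted $E(g,n)$, and the same bound applies. \qed

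\section{Summary and Discussion}\label{sumsec}

The three principles of the introduction are Lemmas \ref{comblem}, \ref{cancellem} and \ref{altlem}. The first two use only identities between trees, with coefficients $\pm1$. This is why Theorem A holds over $\Z$ and for all local systems. Characteristic zero enters only in \S\ref{sizesec}, through the exactness of coinvariants.

\subsection*{Earlier work}
Graphs with beads in a group go back to \cite{GL}. The description by local systems on Outer space is that of \cite{CV,Ku}. Lemma \ref{comblem} adapts the semidirect decomposition of the infinitesimal braid Lie algebra \cite{Koh} to diagrams that also contain splits. Rungs acting on the legs of a diagram were studied by Vogel \cite{Vo}. The induction on the width is modeled on thin position for knots \cite{Ga}. Reductions to graphs with short cycles appear in \cite{GN} for a variant of the IHX relation, and spanning sets of a special shape underlie the computations in \cite{Kn}.

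The published upper bounds for spaces of Jacobi diagrams known to us are factorial; see \cite{Za} and \cite[\S14.5]{CDM}. Theorem B should also be compared with the Euler characteristic of the graph complex without legs, which has size $g^{g+o(g)}$ for even $g$ \cite{Bo}. The top degree thus holds a vanishing fraction of the homology.

\subsection*{Outlook}
An ear with five edges arises in the proof of Theorem \ref{earthm} only in case (a), when both operations are rungs. This is also the configuration that prevents us from lowering the width any further.

\begin{qu}
Is there a constant $N$ such that $\W_N=\D_g$ for all $g$ and all $H$?
\end{qu}

\begin{qu}
Does a bound like that of Theorem B hold at every fixed distance from the top degree?
\end{qu}

\end{document}
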